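\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\VL}{\mathbf{V}=\mathbf{L}}
\newcommand{\coan}{\mathbf{\Pi}^1_1}
\newcommand{\zfn}{\mathrm{ZF}_N}

\begin{document}

\title{$\VL$, forcing, Hausdorff dimension of rings, and $\coan$ sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1966 Erd\H{o}s and Volkmann asked whether a subring of $\R$ can have
Hausdorff dimension strictly between $0$ and $1$. It is known that no analytic
ring can, and that the continuum hypothesis yields subfields of every
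dimension. We show that the question is independent of ZFC: it is consistent
that every subring of $\R$ has dimension $0$ or $1$. We also show that if
$\VL$, then every dimension is attained by a $\coan$ subfield.
\end{abstract}

\maketitle

\section{Introduction and Background}\label{sec:one}

Erd\H{o}s and Volkmann \cite{EV} constructed Borel additive subgroups of $\R$ of
every Hausdorff dimension between $0$ and $1$, and raised the corresponding
question for rings and fields. We write $\dim$ for Hausdorff dimension and
$\sH^t$ for $t$-dimensional Hausdorff outer measure.

\begin{prob}[Erd\H{o}s and Volkmann]\label{EVprob}
Is there a subring $F$ of $\R$ with $0<\dim F<1$?
\end{prob}

For Borel rings the answer is no. Falconer \cite{Fa1} excluded the dimensions
between $1/2$ and $1$. Edgar and Miller \cite{EM} and, independently, Bourgain
\cite{Bo1} excluded all intermediate dimensions, and the proof in \cite{EM}
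applies to analytic rings. For arbitrary rings there is a result in the other
direction, which completes unpublished work of Davies.

\begin{thm}[Mauldin \cite{Ma}]
Assume CH. For every $s\in[0,1]$ there is a subfield of $\R$ of dimension $s$.
\end{thm}

To our knowledge it has remained open whether such a ring can be obtained in
ZFC. We prove that it cannot, and that the theorem of Edgar and Miller cannot be
extended in ZFC from analytic to coanalytic rings.

\begin{thm}\label{mainno}
If ZFC is consistent, then so is ZFC together with the statement that every
subring of $\R$ has dimension $0$ or $1$.
\end{thm}

\begin{thm}\label{mainyes}
Assume $\VL$. For every $s\in[0,1]$ there is a $\coan$ subfield of $\R$ of
dimension $s$.
\end{thm}

Thus Problem \ref{EVprob} is independent of ZFC, and so are its versions for
fields and for $\coan$ rings.

Our starting point is the work of Backs, Jackson and Mauldin \cite{BJM} on
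Maharam's disintegration problem. They attach to the theory of each suitable
countable level of $\mathbf L$ an object which behaves correctly toward all
Borel sets coded in that level. Any one Borel set is then treated correctly at
all but countably many levels, and uniformization and absoluteness make the
result $\coan$.

In section \ref{sec:two} we use this idea, with the Davies--Mauldin method of
adjoining a real, to prove Theorem \ref{mainyes}. The device of coding a stage of
the construction into the points added at that stage comes from \cite{EKM,Mi};
see also \cite{Vi}.

In section \ref{sec:three} we state a combinatorial principle, SP, and show that
it implies a negative answer. The geometric input is Bourgain's projection
theorem.

In sections \ref{sec:four} and \ref{sec:five} we force SP. Again we choose a
point which passes all tests coded in a countable model, but now it must go on
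passing the tests in generic extensions of that model. This requires further
tools. Our trees resemble those of \cite{GS} and \cite[7.3]{BJ}, and we use
Shelah's preservation theorem for countable support iterations.

All logarithms are to base $2$. We identify a point of $[0,1)$ with its binary
expansion, and an element of $2^r$ with a dyadic interval of length $2^{-r}$.

\section{$\VL$ implies the answer is yes for $\coan$ fields}\label{sec:two}

The cases $s=0,1$ are trivial, so fix $0<s<1$. Let $r_n=2^{n^2}$. For
$b\in\{0,1\}$ let $H^b_n$ be the set of reals whose fractional part has binary
digit $0$ in places $\lfloor sr_n\rfloor+1,\dots,r_n$ and digit $b$ in place
$r_n+1$. This set has period $2^{-\lfloor sr_n\rfloor}$, and each period contains
one interval of length $2^{-r_n-1}$. Hence
$H=\limsup_n(H^0_n\cup H^1_n)$ has dimension at most $s$. Fix a recursive
bijection $(i,m)\mapsto\langle i,m\rangle$ of $\omega^2$ onto $\omega$.

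\begin{lem}\label{cantor}
Let $K\subseteq\R$ be a countable field and $e\in2^\omega$. There is a
probability measure, vanishing on all sets of dimension less than $s$, for which
almost every $x$ has the following property.
\begin{itemize}
\item[$(*)$] For each nonconstant $p\in K(X)$ there is an $i$ such that
$p(x)\in H^{e(m)}_{\langle i,m\rangle}$ for all but finitely many $m$.
\end{itemize}
\end{lem}

\begin{proof}
List the nonconstant rational functions as $p_i$. Factoring $p_i'$ over
$\mathbb C$, we find $C_i$ such that for all $n\ge C_i$, each interval in $[0,1]$
of length $\ell\le1/2$ has a closed subinterval of length $\ell/n$ on which $p_i$
has no pole and $\ell^n\le|p_i'|\le\ell^{-n}$.

We build a Cantor set, starting at a large $n$ from an interval of length $1/2$.
At step $n=\langle i,m\rangle$ let $p=p_i$ if $C_i\le n$, and let $p$ be the
identity otherwise. Suppose the intervals of step $n-1$ have length
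$\ell=\ell_{n-1}$. In each of them take a subinterval as above and cut it into
$2m_n$ equal parts, where $m_n$ is largest such that the parts have length at
least $2^{1-\lfloor sr_n\rfloor}\ell^{-n}$. The image of a part under $p$ covers
two periods. So each part contains a closed interval of length
$\ell_n=2^{-r_n-2}\ell^n$ which $p$ maps into $H_n^{e(m)}$. Keep one such
interval in every second part. All points of the resulting Cantor set satisfy
$(*)$.

We have $-\log\ell_n=(1+o(1))r_n$ and $\log m_n=(s+o(1))r_n$, and the gaps at
step $n$ are at least $\varepsilon_n=\ell_{n-1}/(2nm_n)$. Let $\mu$ be the
natural measure and let $q<s$. If $I$ is an interval with
$\varepsilon_n\le|I|<\varepsilon_{n-1}$ and $n$ is large, then
\[
\mu(I)\le\frac1{m_{n-1}}\min\Big(1,\frac{2|I|}{m_n\varepsilon_n}\Big)
\le\frac1{m_{n-1}}\Big(\frac{4n|I|}{\ell_{n-1}}\Big)^q\le|I|^q .
\]
So $\mu$ vanishes on $\sH^q$-null sets.
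\end{proof}

\begin{proof}[Proof of Theorem \ref{mainyes}]
As in \cite[\S4]{BJM}, let $\zfn$ be a large finite fragment of ZF, and let $M_e$
be the term model of a complete theory $e\in2^\omega$ extending $\zfn+\VL$. Let
$U$ be the set of $e$ such that $M_e$ is well-founded and contains $s$. Then $U$
is $\Pi^1_1(s)$. Each $e\in U$ is the theory of a pointwise definable level
$L_{\gamma(e)}$, and the ordinals $\gamma(e)$ are distinct and cofinal in
$\omega_1$. If $M_e$ is an $\omega$-model, let $K_e$ be its field of reals.

Let $\Theta(e,x)$ say that $M_e$ is an $\omega$-model, that $x$ is transcendental
over $K_e$ and satisfies $(*)$ for $K_e$ and $e$, and that for each rational
$q<s$, $x$ avoids every $\sH^q$-null $G_\delta$ set given by a sequence of covers
in $M_e$. The relation $\Theta$ is $\Delta^1_1(s)$. Let $G$ be its $\Pi^1_1(s)$
uniformization, and take $\zfn$ large enough to prove that $G$ uniformizes
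$\Theta$. By Lemma \ref{cantor}, for each $e\in U$ there is a unique $x_e$ with
$G(e,x_e)$. Let $F$ be the field generated by the $x_e$, $e\in U$.

Every $\sH^q$-null set with $q<s$ is avoided by all but countably many $x_e$, so
$\dim F\ge s$.

If $\gamma(e')<\gamma(e)$, then $e'\in L_{\gamma(e)}$. By $\Sigma^1_1$
absoluteness this model has an $x$ with $\Theta(e',x)$, and hence an $x$ with
$G(e',x)$. By $\Pi^1_1$ absoluteness, $x_{e'}\in K_e$.

Now let $y\in F\setminus\mathbb Q$. Write $y\in\mathbb Q(x_{e_1},\dots,x_{e_n})$
with $n$ minimal and $\gamma(e_n)$ largest. Then $y=p(x_{e_n})$ for a nonconstant
$p\in K_{e_n}(X)$. By $(*)$ we have $y\in H$, which shows $\dim F\le s$. Also by
$(*)$, $e_n$ is recursive in $y$. The other $e_i$ and $x_{e_i}$ lie in $M_{e_n}$,
and $x_{e_n}$ is algebraic over $K_{e_n}(y)$. So all of these are $\Delta^1_1(y)$.
Therefore $y\in F$ if and only if
\[
\exists n\ \exists (e_i,x_i)_{i<n}\in\Delta^1_1(y)\
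\big[\,\forall i<n\,(e_i\in U\wedge G(e_i,x_i))\ \wedge\
y\in\mathbb Q(x_i:i<n)\big].
\]
This condition is $\Pi^1_1(s)$ by Kleene's theorem on restricted quantification.
\end{proof}

\section{The answer is no assuming the existence of special sets}\label{sec:three}

We begin with some parameters. Let $B_0=2$, $B_{j+1}=2^{2^{B_j}}$ and
$d_j=B_j^{j^2}$. For $j\ge1$ put
\[
b_k(j)=2^{B_{j-1}^k}.
\]
Let $\sR=\{\lceil2^{\sqrt n}\rceil:n\in\omega\}$ be our set of \emph{scales}. The
ratio of consecutive scales tends to $1$. The $j$th \emph{block} is
$\sR_j=\sR\cap(d_{j-1},d_j]$.

\begin{defn}
Let $0<t<1$. A \textbf{$t$-decoder} is a function $D$ assigning a set
$D(r,w)\subseteq2^r$ to each $r\in\sR$ and $w\in2^{<\omega}$, such that for some
$\tau<t$ we have $|D(r,w)|\le2^{\tau r}$ for all large $r$ and all $w$.

An \textbf{advice of class $k$} at block $j$ is a set of at most $b_k(j)$ pairs
$(r,w)$ with $r\in\sR_j$ and $|w|\le b_k(j)r$. It \textbf{catches} $c\in2^\omega$
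via $D$ if $c\res r\in D(r,w)$ for one of its pairs. Otherwise $c$
\textbf{escapes} it. If $g=(g_j)_{j\ge1}$ is a sequence of advices, one at each
block, we say $c$ escapes $g$ if it escapes $g_j$ for all large $j$.
\end{defn}

We have $\log b_{j+3}(j)=o(d_{j-1})$. For fixed $k$ and large $j$ we also have
\begin{equation}\label{sizes}
|\sR_j|^3\le b_2(j),\qquad b_k(j-1)\le B_{j-1}/4,
\end{equation}
and there are at most $b_1(j)$ sequences $(g_1,\dots,g_{j-2})$ of advices of
class $k$. For the last assertion, note that there are at most $2^{B_i^{i^2+3}}$
advices of class $k$ at a large block $i$.

\begin{lem}\label{null}
If $D$ is a $t$-decoder and $g_j$ has class $j+3$ for all large $j$, then
$\sH^t$-almost every $c$ escapes $g$ via $D$.
\end{lem}

\begin{proof}
The points caught at scale $r$ lie in $2^{(\tau+o(1))r}$ intervals of length
$2^{-r}$, and $\sum_r2^{(\tau-t+o(1))r}<\infty$.
\end{proof}

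\begin{defn}
A set $K\subseteq[0,1)$ is \textbf{special} for $D$ provided:
\begin{enumerate}
\item there are sets $T_r\subseteq2^r$ with $\log|T_r|=o(r)$ such that each
$c\in K$ has $c\res r\in T_r$ for all large $r$;
\item for every advice sequence $g$ of class $2$, some $c\in K$ escapes $g$ via
$D$.
\end{enumerate}
SP is the statement that for every $t\in(0,1)$ and every $t$-decoder $D$, each
$F\subseteq[0,1)$ with $\sH^t(F)>0$ has a subset which is special for $D$.
\end{defn}

Write $\delta=2^{-r}$. By $\delta$-squares and $\delta$-intervals we mean dyadic
ones in $[0,1)^2$ and $[0,1)$, and $\ell(Q)$ denotes side length. We use the
projection theorem of Bourgain \cite{Bo2} in the form given in
\cite[Theorem 1]{He}. The constants which arise in passing to dyadic sets and to
the maps $x+cy$ are absorbed by decreasing $\varepsilon$.

\begin{thm}[Bourgain]\label{proj}
Let $0<s<1$ and $\kappa>0$. For all sufficiently small $\varepsilon>0$ the
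following holds when $r$ is large. Let $Z$ be a set of $\delta$-squares and $\mu$
a probability measure on the set of $\delta$-intervals. Suppose that
\[
|Z|\ge\delta^{-2s+\varepsilon},\qquad
|Z\cap Q|\le\delta^{-\varepsilon}\ell(Q)^\kappa|Z|,\qquad
\mu(I)\le\delta^{-\varepsilon}\ell(I)^\kappa
\]
for all dyadic squares $Q$ and intervals $I$ of side at least $\delta$. Then some
$\delta$-interval of positive measure has a left endpoint $c$ with this property:
if $Z'\subseteq Z$ and $|Z'|\ge\delta^\varepsilon|Z|$, then at least
$\delta^{-s-\varepsilon}$ intervals of length $\delta$ are needed to cover
$\{x+cy:(x,y)\in\bigcup Z'\}$.
\end{thm}

\begin{thm}\label{SPno}
SP implies that every subring of $\R$ has dimension $0$ or $1$.
\end{thm}

\begin{proof}
Suppose $F$ is a subring of dimension $s\in(0,1)$, and let $F_0=F\cap[0,1)$. As
$F$ is a dense group, countably many translates of $F_0$ cover it, so
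$\dim F_0=s$. Put $\kappa=s/2$ and $t=3s/4$. Take $\varepsilon<s$ from Theorem
\ref{proj}, and let $\sigma=2s-\varepsilon/2$ and
$M=\lfloor4/\varepsilon\rfloor$. We construct a $t$-decoder for which $F_0$ has
no special subset. Throughout, $r$ is a large element of $\sR$.

Since $\dim F<s+\varepsilon/2$ and consecutive scales have ratio tending to $1$,
there are sets $J_r$, each a union of at most $\delta^{-s-\varepsilon/2}$
intervals of length $\delta$, such that every point of $F\cap[0,2)$ lies in
infinitely many $J_r$. For a $\delta$-interval $I$, let $A_r(I)$ be the set of
$\delta$-squares containing a point $(x,y)$ with $x+cy\in J_r$ for some $c\in I$.
The \emph{$q$-content} of a set of $\delta$-cubes is the least value of
$\sum\ell(Q)^q$ over its covers by dyadic cubes of side at least $\delta$.

\smallskip
\emph{Step 1: exceptional intervals.}
Let $Z$ be a set of $\delta$-squares. Remove from $Z$ its part inside each dyadic
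$Q$ with $|Z\cap Q|>\delta^{-\varepsilon/2}\ell(Q)^\kappa|Z|$. If fewer than
$\delta^{-2s+\varepsilon}$ squares remain, remove these too. Call the result
$Z^*$. The maximal such $Q$ are disjoint, so they satisfy
$\sum\ell(Q)^\kappa\le\delta^{\varepsilon/2}$. Since $\sigma\ge\kappa$, the set
$Z\setminus Z^*$ has $\sigma$-content at most $2\delta^{\varepsilon/2}$. Let
\[
E_r(Z)=\{I:|Z^*\cap A_r(I)|>\delta^{\varepsilon/2}|Z|\}.
\]

We claim that $E_r(Z)$ has $\kappa$-content at most $\delta^\varepsilon$.
Otherwise the dyadic Frostman lemma gives a probability measure on $E_r(Z)$ as in
Theorem \ref{proj}. Since $E_r(Z)\neq\emptyset$, we have
$|Z^*|>\delta^{\varepsilon/2}|Z|$, so $Z^*$ also satisfies the hypotheses of that
theorem. But if $c$ is the left endpoint of $I\in E_r(Z)$, then $x+cy$ maps
$Z^*\cap A_r(I)$ into the $3\delta$-neighborhood of $J_r$. This neighborhood is
covered by $7\delta^{-s-\varepsilon/2}$ intervals of length $\delta$, a
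contradiction.

\smallskip
\emph{Step 2: the decoder.}
For sequences $u$ of $\delta$-intervals define $Z_r(u)$ as follows:
$Z_r(\emptyset)$ consists of all $\delta$-squares, and
$Z_r(u^\frown I)=Z_r(u)^*\cap A_r(I)$. For each $u$ of length at most $M$ fix a
dyadic cover of $E_r(Z_r(u))$ witnessing Step 1. Its intervals have lengths
$2^{-n}$ with $2\varepsilon r\le n\le r$. Replace each one by the interval
containing it at the largest scale $\rho\in\sR$ with $\rho\le n$. Then
$\varepsilon r\le\rho\le r$.

Let $w_{r,u}$ be a string of length $O(r)$ coding $(r,u)$, and let
$D(\rho,w_{r,u})$ be the set of intervals obtained at scale $\rho$. All other
values of $D$ are empty. If $\rho^+$ is the scale after $\rho$, then
$|D(\rho,w)|\le2^{\kappa\rho^+}$. Thus $D$ is a $t$-decoder.

\smallskip
\emph{Step 3: no subset is special.}
Let $K\subseteq F_0$ satisfy (1), with sets $T_r$. Let $X_r$ be the union of the
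sets $Z_r(u)\setminus Z_r(u)^*$ for $u\in T_r^{\le M}$. As $\log|T_r|=o(r)$, the
$\sigma$-content of $X_r$ is at most $\delta^{\varepsilon/4}$ for large $r$. So
$\limsup X_r$ is $\sH^\sigma$-null. By Marstrand's product inequality, which
holds for arbitrary sets \cite[Chapter 5]{Fa2}, $\dim F_0^2\ge2s>\sigma$. Choose
$z=(x,y)\in F_0^2$ lying in only finitely many $X_r$.

For large $r$ build a sequence $u$ from $T_r$, keeping $z$ in $Z_r(u)$. Since
$z\notin X_r$, we have $z\in Z_r(u)^*$. If some
$I\in T_r\setminus E_r(Z_r(u))$ has $z\in A_r(I)$, append it to $u$. Each step
multiplies $|Z_r(u)|$ by at most $\delta^{\varepsilon/2}$, so there are at most
$M$ steps. The final sequence $u_r$ satisfies
\begin{equation}\label{stop}
I\in T_r\ \text{ and }\ z\in A_r(I)\quad\Longrightarrow\quad
I\in E_r(Z_r(u_r)).
\end{equation}
For large $j$ let $g_j$ consist of the pairs $(\rho,w_{r,u_r})$ with
$\rho\in\sR_j$, $r\in\sR$ and $\rho\le r\le\rho/\varepsilon$. By \eqref{sizes}
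this is an advice of class $2$. Let the remaining $g_j$ be empty.

If $c\in K$, then $x+cy\in F\cap[0,2)$, so $z\in A_r(c\res r)$ for infinitely
many $r$. By \eqref{stop}, $c\res r\in E_r(Z_r(u_r))$ for infinitely many $r$.
Hence infinitely many $g_j$ catch $c$, and (2) fails.
\end{proof}

\section{Construction of a tree forcing which keeps points from being caught}
\label{sec:four}

Fix $t\in(0,1)$. We first prove two finite lemmas. The first is a multiplicative
weights argument of the kind used in \cite{LW}. For $x_1,\dots,x_i\in2^\omega$
put
\[
[x_1,\dots,x_i]_j=\{(r,\ x_1\res r^\frown\cdots{}^\frown x_i\res r):r\in\sR_j\}.
\]
If $k\ge1$, $j$ is large and $i\le b_{k+1}(j)$, this is an advice of class $k+1$.

\begin{lem}\label{weights}
For every $t$-decoder $D$ and $k\ge1$ there is a $t$-decoder $D^{(k)}$ with the
following property for large $j$. Call a sequence $x_1,x_2,\dots$ \emph{free at
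$j$} if each $x_{i+1}$ escapes $[x_1,\dots,x_i]_j$ via $D^{(k)}$. Then no advice
of class $k$ at block $j$ catches, via $D$, all terms of a free sequence of
length $b_{k+1}(j)$.
\end{lem}

\begin{proof}
Let $\tau<t$ witness that $D$ is a decoder, and put $\gamma=(t-\tau)/3$. For
$r\in\sR_j$ let $b=b_k(j)$ and $\lambda=2^{\gamma r}$. Given $x_1,\dots,x_i$,
assign to each string $w$ of length at most $br$ the weight $\lambda^{n(w)}$,
where $n(w)$ is the number of $h\le i$ with $x_h\res r\in D(r,w)$. Let $W_i$ be
the total weight. Define
$D^{(k)}(r,x_1\res r^\frown\cdots{}^\frown x_i\res r)$ to be the set of $y\in2^r$
for which the strings $w$ with $y\in D(r,w)$ have total weight at least
$W_i/\lambda^2$. All other values are empty. Counting shows that these sets have
size at most $\lambda^22^{\tau r}$, so $D^{(k)}$ is a $t$-decoder.

Along a free sequence, $W_{i+1}\le(1+1/\lambda)W_i$. For large $j$ we have
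$m=b_{k+1}(j)\le\lambda$, and so $W_m\le2^{br+3}$. Thus $n(w)\le2b/\gamma$ at the
end, for every $w$ and every $r\in\sR_j$. An advice of class $k$ therefore
catches at most $2b^2/\gamma<m$ of the terms.
\end{proof}

For a family $\sA$ of subsets of a finite set $\Sigma$, write $\|\sA\|\ge n$ if
every subset of $\Sigma$ of size at most $n$ is contained in a member of $\sA$.
The \emph{norm} $\|\sA\|$ is the largest such $n$. By taking the union of two
witnesses we see that
\begin{equation}\label{sub}
\|\sA_1\cup\sA_2\|\ge n_1+n_2\quad\Longrightarrow\quad
\|\sA_1\|\ge n_1\ \text{ or }\ \|\sA_2\|\ge n_2 .
\end{equation}

\begin{lem}\label{two}
Let $D$ be a $t$-decoder, $k\ge1$ and $a\ge k+2$, and let $j$ be large. Suppose
$\|\sA\|\ge b_{a+1}(j)$, and that to each $S\in\sA$ are assigned advices $g^-(S)$
and $g(S)$ of class $k$ at blocks $j-1$ and $j$. Then there are advices $h^-$ and
$h$ of class $k+1$ at these blocks such that, whenever $c$ escapes both via
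$D^{(k)}$,
\[
\big\|\{S\in\sA:c\text{ escapes }g^-(S)\text{ and }g(S)\text{ via }D\}\big\|
\ge b_a(j).
\]
\end{lem}

\begin{proof}
Put $m^-=b_{k+1}(j-1)$, $m=b_{k+1}(j)$ and $n_i=b_{a+1}(j)/(4m)^i$. By
\eqref{sizes}, $n_i$ is an integer and $n_i\ge b_a(j)$ for $i\le m^-$.

Let $\sA_0=\sA$. Suppose $\sA_i$ and $x_1,\dots,x_i$ are defined. If possible,
choose $x_{i+1}$ keeping the sequence free at $j-1$ and such that
\[
\sA_{i+1}=\{S\in\sA_i:g^-(S)\text{ catches }x_{i+1}\}
\]
has norm at least $n_{i+1}$. For $S\in\sA_i$, the advice $g^-(S)$ catches
$x_1,\dots,x_i$. So by Lemma \ref{weights} the process stops at some $i<m^-$. Put
$h^-=[x_1,\dots,x_i]_{j-1}$, $\sA'=\sA_i$ and $n=n_i$. Then $\|\sA'\|\ge n$, and
if $c$ escapes $h^-$ via $D^{(k)}$, then
\begin{equation}\label{low}
\|\{S\in\sA':g^-(S)\text{ catches }c\}\|<n/(4m).
\end{equation}

Next let $Y$ be the set of $y$ for which
$\{S\in\sA':y\text{ escapes }g(S)\}$ has norm less than $n/m$. For $y\in Y$ there
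is $P_y\subseteq\Sigma$ of size at most $n/m$ such that $g(S)$ catches $y$
whenever $P_y\subseteq S\in\sA'$. Given any $m$ elements of $Y$, some $S\in\sA'$
contains all their sets $P_y$, and $g(S)$ catches all of them. By Lemma
\ref{weights}, a maximal sequence $y_1,\dots,y_l$ from $Y$ which is free at $j$
has $l<m$. By maximality, $h=[y_1,\dots,y_l]_j$ catches every element of $Y$ via
$D^{(k)}$.

If $c$ escapes $h^-$ and $h$, then $c\notin Y$. By \eqref{low} and \eqref{sub},
the family in the statement has norm at least $n/m-n/(4m)\ge n_{i+1}\ge b_a(j)$.
\end{proof}

We now define the forcing. Let $\iota\in\{0,1\}$, and let
$\varphi:\omega\to\omega$ be nondecreasing and unbounded with $\varphi(j)\le j$.
The \emph{levels} are the integers $j\ge2$ of parity $\iota$. An \emph{option} at
level $j$ is a set of at most $b_{\varphi(j)}(j)$ binary strings of length
$B_j^{\varphi(j)}$. A \emph{node of level $j$} is a sequence consisting of one
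option at each level below $j$. For large $j$ there are at most
$2^{2B_j^{\varphi(j)+1}}$ options at level $j$. Consequently, for large $j$,
\begin{equation}\label{nodes}
\text{there are at most }b_{\varphi(j-1)+2}(j-1)\text{ nodes of level }j.
\end{equation}

Let $p$ be a nonempty tree of nodes without terminal nodes. The norm of
$\nu\in p$ is the norm of $\{S:\nu^\frown S\in p\}$, and $p^\nu$ is the tree of
nodes of $p$ comparable with $\nu$. We say $p$ is \emph{$(j,a)$-large} if each of
its nodes of level $i\ge j$ has norm at least $b_a(i)$.

\begin{defn}
$Q(\varphi,\iota)$ is the set of trees $p$ such that for every $a$ there is a $j$
for which $p$ is $(j,a)$-large. It is ordered by inclusion.
\end{defn}

The full tree is a condition. The generic branch $(S_j)$ satisfies
\begin{equation}\label{loc}
x\res B_j^{\varphi(j)}\in S_j\quad\text{for all large levels }j
\end{equation}
for every $x\in2^\omega$ of the ground model, since imposing this above some level
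lowers norms by at most one.

Let $\dot g$ be a name for an advice sequence of class $k$. We say $p$
\emph{reads $\dot g$ from $j$} if for each $\nu\in p$ of level $i\ge j$, the
condition $p^\nu$ decides $\dot g_1,\dots,\dot g_{i-2}$. In that case
$p^{\nu^\frown S}$, whose stem has level at least $i+2$, decides $\dot g_{i-1}$
and $\dot g_i$.

\begin{lem}\label{read}
Let $\dot g$ be as above, let $O$ be open dense, let $a\ge1$, and let $j$ be a
level which is large in terms of $k$. Every $(j,a+2)$-large condition $p$ has a
$(j,a)$-large extension $q$, with the same nodes of level $j$, which reads
$\dot g$ from $j$ and has a level at which all $q^\nu$ are in $O$.
\end{lem}

\begin{proof}
We first meet $O$ with a $(j,a+1)$-large extension. Let $X$ be the least set of
nodes of $p$ of level at least $j$ which contains a node $\nu$ of level $i$
whenever either
\begin{itemize}
\item $p^\nu$ has an $(i,a+1)$-large extension in $O$, or
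\item $\|\{S:\nu^\frown S\in X\}\|\ge b_{a+1}(i)$.
\end{itemize}
Suppose some $\nu$ of level $j$ is not in $X$. Starting at $\nu$ and passing only
to successors outside $X$, we lose at most half of each norm, by \eqref{sub}. So
we obtain a condition. Extend it into $O$. Any sufficiently high node of the
extension is in $X$ by the first clause, a contradiction. Thus all nodes of level
$j$ are in $X$. Induction on the generation of $X$ gives the required extension
as a finite union of members of $O$.

Repeat this at higher and higher levels, with exponents tending to infinity and
with the dense sets deciding $\dot g_1,\dot g_2,\dots$. The intersection is a
$(j,a+1)$-large condition $p'$ in which each $\dot g_n$ is decided by the nodes
of some level.

For each $n$, thin $p'$ downward from a level deciding
$\dot g_1,\dots,\dot g_n$ to level $j$. At a node of level $i$, keep a family of
successors which agree on $\dot g_l$ for all $l\le\min(n,i-2)$. There are at most
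$b_1(i)$ possibilities, so by \eqref{sub} we need only divide the norm by
$b_1(i)$ and round down. Call the result $q_n$. Some subsequence of the $q_n$
converges level by level to a tree $q$, and $q$ is a $(j,a)$-large condition.
Each $\dot g_l$ is decided at a fixed level of $p'$, up to which $q$ agrees with
infinitely many $q_n$. So $q$ reads $\dot g$ from $j$.
\end{proof}

Fix a countable family $\sD$ of $t$-decoders closed under pointwise finite unions
and under the operations $D\mapsto D^{(k)}$. Let $C$ be the set of triples
$f=(D,k,g)$ with $D\in\sD$, $k\ge1$ and $g$ an advice sequence of class $k$. It is
naturally a closed subset of $\omega^\omega$. Write $f\sqsubseteq_nc$ if $c$
escapes $g_j$ via $D$ for all $j\ge n$. Below, $N$ is a countable elementary
submodel of a large $H(\chi)$ containing $\sD$ and the forcing in question.

\begin{defn}\label{pres}
We say $c$ \textbf{covers} $N$ if for each $f\in C\cap N$ there is an $n$ with
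$f\sqsubseteq_nc$. We say $c$ \textbf{$\varphi$-covers} $N$ if it escapes, via
each $D\in\sD$, every sequence $g\in N$ such that $g_j$ has class $\varphi(j)+3$
for all large $j$.

A forcing $P$ \textbf{preserves $c$ over $N$} if the following holds. Let
$\dot f_1,\dots,\dot f_l\in N$ be names for elements of $C$. Let $(p_n)\in N$ be
a decreasing sequence with $p_n\Vdash\dot f_i\res n=f_i^*\res n$, and suppose
$f_i^*\sqsubseteq_{n_i}c$ for each $i$. Then some $N$-generic $q\le p_0$ forces
that $c$ covers $N[G]$ and that $\dot f_i\sqsubseteq_{n_i}c$ for each $i$.
\end{defn}

Passing to a subsequence, we may assume in this definition that the decoders and
classes of the $\dot f_i$ are fixed, and that $p_n$ decides their advices at the
blocks below $n$. Taking unions gives a single $D\in\sD$ and a single name
$\dot g$ of fixed class. To obtain $\dot f_i\sqsubseteq_{n_i}c$ for all $i$, it is
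then enough that for some $n$,
\begin{equation}\label{enough}
q\le p_n\quad\text{and}\quad
q\Vdash c\text{ escapes }\dot g_j\text{ via }D\text{ for all }j\ge n.
\end{equation}

\begin{prop}\label{Qpres}
If $c$ $\varphi$-covers $N$, then $Q(\varphi,\iota)$ preserves $c$ over $N$.
\end{prop}

\begin{proof}
Suppose $p$ reads $\dot g$ from $j$, and let $\nu\in p$ have level $i\ge j$. Call
a successor $S$ of $\nu$ \emph{good} for $(D,\dot g)$ if $c$ escapes, via $D$, the
values of $\dot g_{i-1}$ and $\dot g_i$ decided by $p^{\nu^\frown S}$. Call $p$
\emph{$(j,a)$-safe} if at each such node the good successors have norm at least
$b_a(i)$.

\smallskip
\emph{Claim.} Let $D\in\sD$, let $\dot g\in N$ have class $k$, and let
$a\ge k+2$. Let $(q_n,j_n)_n\in N$, where $j_n\ge n$ and $q_n$ is
$(j_n,a+1)$-large and reads $\dot g$ from $j_n$. Then $q_n$ is $(j_n,a)$-safe for
all large $n$.

\smallskip
Work in $N$. For each large level $i$, each $n$ with $j_n\le i$, and each
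$\nu\in q_n$ of level $i$, apply Lemma \ref{two} to the successors of $\nu$. Let
$h_{i-1}$ and $h_i$ be the unions of the advices obtained. By \eqref{nodes}, each
is a union of at most $(i+1)\,b_{\varphi(i-1)+2}(i-1)$ advices of class $k+1$. So
$h_l$ has class $\varphi(l)+3$ for all large $l$. Since $h\in N$, the point $c$
escapes $h$ via $D^{(k)}$. The claim follows from Lemma \ref{two}.

\smallskip
Now let $(p_n)$, $D$ and $\dot g$ be as in \eqref{enough}, with $\dot g$ of class
$k$, and put $a_0=k+2$. Using Lemma \ref{read} in $N$, choose $q_n\le p_n$ and a
level $j_n\ge n+2$ such that $q_n$ has just one node of level $j_n$, is
$(j_n,a_0+1)$-large, and reads $\dot g$ from $j_n$. For each $i$, take the union
of the values of $\dot g_i$ decided by those $q_n$ with $n\le i\le j_n-2$. These
unions form a sequence in $N$ which has class $k+1$ at large blocks, so $c$
escapes it. By this and the claim, we can fix $n$ such that $q_n$ is
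$(j_n,a_0)$-safe and forces that $c$ escapes $\dot g_i$ for $n\le i\le j_n-2$.
Put $q^0=q_n$, $j^0=j_n$ and $(D^0,\dot g^0)=(D,\dot g)$.

List the open dense sets in $N$ as $O_1,O_2,\dots$. List also all pairs consisting
of a decoder in $\sD$ and a name in $N$ for an advice sequence of fixed class. Let
$(D^m,\dot g^m)$ be the union of $(D^0,\dot g^0)$ and the first $m$ of these
pairs. Choose $a_m\to\infty$ with $a_m$ exceeding the class of $\dot g^m$ by at
least $2$.

Suppose $q^m\in N$ and $j^m$ are defined. For every large level $j$, Lemma
\ref{read} gives a $(j,a_{m+1}+1)$-large extension of $q^m$ with the same nodes of
level $j$, which reads $\dot g^{m+1}$ from $j$ and meets $O_{m+1}$ as in that
lemma. We can choose this sequence of extensions in $N$. By the claim, one of
them, with $j=j^{m+1}>j^m$, is $(j^{m+1},a_{m+1})$-safe for
$(D^{m+1},\dot g^{m+1})$. Call it $q^{m+1}$.

Let $q$ be the tree which follows $q^0$ below level $j^0$, and which at each level
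in $[j^m,j^{m+1})$ keeps exactly the successors in $q^m$ that are good for
$(D^m,\dot g^m)$. The later steps do not change these levels. So $q$ is a
condition extending every $q^m$. A finite subset of $O_m\cap N$ is predense below
$q^m$, so $q$ is $N$-generic. Finally, $q$ forces that $c$ escapes $\dot g^m_i$
via $D^m$ for all $i\ge j^m-1$. This gives \eqref{enough}, and shows that $q$
forces $c$ to cover $N[G]$.
\end{proof}

By Lemma \ref{null}, every $N$ is $\varphi$-covered by some $c$. Hence
$Q(\varphi,\iota)$ is proper.

\section{Construction of a model in which special sets exist}\label{sec:five}

Proposition \ref{Qpres} assumes that $c$ $\varphi$-covers $N$, but concludes only
that $c$ covers $N[G]$. We recover the stronger hypothesis by making the next
$\varphi$ generically slow.

Let $\mathbb L$ be Laver forcing. It is proper and adds a strictly increasing
dominating real $\ell$. It also has the Laver property: if a function $g$ in the
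extension has $g(j)$ in a finite set given in the ground model for each $j$, then
there is $H$ in the ground model with $|H(j)|\le2^j$ and $g(j)\in H(j)$ for all
$j$. See \cite[7.3]{BJ}. Put
\[
\varphi_\ell(j)=|\{n:\ell(n)<j\}|,\qquad
P(\iota)=\mathbb L*\dot Q(\varphi_\ell,\iota).
\]

\begin{lem}\label{laver}
If $c$ covers $N$, then every $N$-generic condition of $\mathbb L$ forces that $c$
$\varphi_\ell$-covers $N[G]$. Moreover, $\mathbb L$ preserves $c$ over $N$.
\end{lem}

\begin{proof}
Let $G$ contain an $N$-generic condition, let $D\in\sD$, and let $g\in N[G]$ with
$g_j$ of class $\varphi_\ell(j)+3\le j+3$ for large $j$. Changing finitely many
terms, we may assume this for all $j$. By the Laver property and genericity over
$N$, there is $H\in N$ with $|H(j)|\le2^j$ and $g_j\in H(j)$. Let $h^k_j$ be the
union of the members of $H(j)$ which have class $k$. Then $h^k\in N$ has class
$k+1$. So there is a function $\theta$ in the ground model such that $c$ escapes
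$h^k_j$ via $D$ for all $j\ge\theta(k)$. If $j$ is large and
$n=\varphi_\ell(j)$, then $j>\ell(n-1)\ge\theta(n+3)$, because $\ell$ is
dominating. As $g_j\subseteq h_j^{n+3}$, the point $c$ escapes $g_j$.

For the second assertion let $(p_n)$, $D$ and $\dot g$ be as in \eqref{enough},
with $\dot g$ of class $k$. In $N$ choose $p_n'\le p_n$ and sets $H_n(j)$ of at
most $2^j$ advices of class $k$, such that $p_n'$ forces $\dot g_j\in H_n(j)$ for
all $j$. Let $h_j=\bigcup_{n\le j}\bigcup H_n(j)$. This has class $k+1$ for large
$j$, so for some $n$ the point $c$ escapes $h_j$ for all $j\ge n$. Any
$N$-generic $q\le p_n'$ satisfies \eqref{enough}, and forces that $c$ covers
$N[G]$ by the first assertion.
\end{proof}

\begin{prop}\label{step}
If $c$ covers $N$, then $P(\iota)$ preserves $c$ over $N$.
\end{prop}

\begin{proof}
Let $(p_n,\dot q_n)$, $\dot f_i$, $f_i^*$ and $n_i$ be as in Definition
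\ref{pres}. In an extension by $\mathbb L$ below $p_0$, define a decreasing
sequence in $Q(\varphi_\ell,\iota)$ as follows. Its $n$th term is $\dot q_n$ as
long as $p_n$ is in the generic filter. After that, continue with any decreasing
sequence deciding longer and longer initial segments of the $\dot f_i$. Let
$\dot f_i^{**}$ name the limit of the values decided. All this can be done in $N$,
and $p_n\Vdash\dot f_i^{**}\res n=f_i^*\res n$.

By Lemma \ref{laver}, some $N$-generic $p\le p_0$ forces that $c$
$\varphi_\ell$-covers $N[G]$ and that $\dot f_i^{**}\sqsubseteq_{n_i}c$ for all
$i$. In the extension, apply Proposition \ref{Qpres} to $N[G]$ and the sequence
just defined. If $\dot q$ names the resulting condition, then $(p,\dot q)$ is as
required.
\end{proof}

We say a proper forcing \emph{preserves $\sqsubseteq$} if it preserves $c$ over
$N$ whenever $c$ covers $N$. The relations $\sqsubseteq_n$ increase with $n$ and
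are arithmetical in a real coding $\sD$. Each set $\{f:f\sqsubseteq_nc\}$ is
closed, and by Lemma \ref{null} every countable subset of $C$ has a bound. These
are the hypotheses of the following theorem; see \cite[Theorem 6.1.13]{BJ} or
\cite[\S5]{Go}.

\begin{thm}[Shelah]\label{iter}
A countable support iteration of proper forcings which preserve $\sqsubseteq$
preserves $\sqsubseteq$.
\end{thm}

\begin{thm}\label{model}
Assume CH. Force with the countable support iteration of length $\omega_2$ whose
$\alpha$th iterand is $P(\iota)$, where $\iota$ is the parity of $\alpha$. Then SP
holds in the extension.
\end{thm}

\begin{proof}
Let $V_\alpha$ denote the extension by the first $\alpha$ stages. We use the usual
facts about such iterations \cite[Chapter 6]{BJ}, \cite{Go}. The iteration is
proper and $\aleph_2$-cc, and CH holds in $V_\alpha$ for $\alpha<\omega_2$. No new
reals appear at stages of uncountable cofinality. The final model is an extension
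of $V_\alpha$ by a countable support iteration of the remaining iterands.

In $V_{\omega_2}$, let $D$ be a $t$-decoder and let $F\subseteq[0,1)$ have
$\sH^t(F)>0$. By closing off, we find $\alpha<\omega_2$ of cofinality $\omega_1$
such that $D\in V_\alpha$, the set $K=F\cap V_\alpha$ belongs to $V_\alpha$, and
$K$ is not contained in any $\sH^t$-null $G_\delta$ set coded in $V_\alpha$. We
show that $K$ is special for $D$.

\smallskip
\emph{Property} (1).
For $i=0,1,2$ let $\varphi_i$ and $(S^i_j)$ be the function and the branch added
at stage $\alpha+i$. For each level $j$ of that stage put
\[
I^i_j=\big[B_{j-1}^{\varphi_i(j)+1},\,B_j^{\varphi_i(j)}\big].
\]
Each Laver real dominates all shifts of the preceding one. Hence
$\varphi_{i+1}(j+1)+1\le\varphi_i(j)$ for $i=0,1$ and large $j$. It follows that
for large $j$ of the parity of $\alpha$, each of the intervals
\[
I^2_j,\quad I^0_j,\quad I^1_{j+1},\quad I^2_{j+2}
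\]
meets the next. So every large $r$ lies in some $I^i_j$. Choose one, and put
$T_r=\{w\res r:w\in S^i_j\}$. Then
$\log|T_r|\le B_{j-1}^{\varphi_i(j)}\le r/B_{j-1}$, so $\log|T_r|=o(r)$. By
\eqref{loc}, each $c\in K$ has $c\res r\in T_r$ for all large $r$.

\smallskip
\emph{Property} (2).
Work in $V_\alpha$, and fix a family $\sD$ as in section \ref{sec:four} with
$D\in\sD$. Proposition \ref{step} holds in every later model. By Theorem
\ref{iter}, the rest of the iteration preserves $\sqsubseteq$. Let $p$ be a
condition in it, and let $\dot g$ be a name for an advice sequence of class $2$.
Take a countable $N$ containing these objects. By Lemma \ref{null}, the points
which do not cover $N$ form an $\sH^t$-null set. Hence some $c\in K$ covers $N$.

Choose in $N$ a decreasing sequence below $p$ which decides longer and longer
initial segments of $(D,2,\dot g)$, with limit $f^*$. Since $f^*\in N$, we have
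$f^*\sqsubseteq_nc$ for some $n$. Therefore some $q\le p$ forces that $c$ escapes
$\dot g$ via $D$. As $p$ and $\dot g$ were arbitrary, (2) holds in
$V_{\omega_2}$.
\end{proof}

Theorem \ref{mainno} follows from Theorems \ref{SPno} and \ref{model}.

The continuum is $\aleph_2$ in our model, and the model excludes all intermediate
dimensions at once. This suggests two questions.

\begin{prob}
Is it consistent with $2^{\aleph_0}>\aleph_2$ that every subring of $\R$ has
dimension $0$ or $1$?
\end{prob}

\begin{prob}
Is it consistent that some, but not all, numbers in $(0,1)$ are dimensions of
subrings of $\R$?
\end{prob}

\end{document}
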